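\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tin}{\theta^{\mathrm{in}}}
\allowdisplaybreaks

\begin{document}
\title[Non-uniqueness of Leray--Hopf solutions to the 2-d QG equations]{Non-uniqueness in law of Leray--Hopf solutions to the two-dimensional surface quasi-geostrophic equations with and without random noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

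\begin{abstract}
We consider the two-dimensional surface quasi-geostrophic equations with dissipation $\Lambda^{\gamma}$ and additive noise. For every $\gamma\in(0,\frac52)$ and a dense set of initial data, we construct a continuum of Leray--Hopf solutions whose laws are mutually singular. For $\gamma\ge\frac52$, Leray--Hopf solutions are unique. There is no deterministic force, and the noise may vanish. If $\gamma<2$, the solutions also satisfy the $L^2$ energy inequality; in particular, Leray solutions of the unforced critical equation are not unique. The proof rests on a Floquet instability of an explicit log-periodic radial vortex, which we detect by a trace formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from physics and mathematics}
The two-dimensional (2-d) surface quasi-geostrophic (QG) equations govern the temperature on the boundary of a rapidly rotating stratified fluid. Since \cite{CMT} they have also served as a model of the three-dimensional (3-d) Euler and Navier--Stokes (NS) equations. A basic question about such models is whether a random force makes the evolution unique, at least in law. The question matters most for Leray--Hopf solutions, which obey the energy inequality, because these are the solutions that Galerkin approximations produce. We answer it for the QG equations, for every power of the dissipation, when the noise takes values in the scale-invariant Sobolev space.

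\subsection{Previous works}
Let $\T^2\triangleq(\R/2\pi\Z)^2$, $x^\perp\triangleq(-x_2,x_1)$, and $\Lambda\triangleq(-\Delta)^{\frac12}$. Yamazaki \cite{Y} studied the QG momentum equations
\begin{equation}\label{mom}
dv+[(u\cdot\nabla)v-(\nabla v)^T\cdot u+\nabla p+\Lambda^\gamma v]dt=dB,\qquad \nabla\cdot v=0,\qquad u=\Lambda v,
\end{equation}
on $\T^2$, where $B$ is a $GG^*$-Wiener process with values in the mean-zero divergence-free fields. In terms of $\theta\triangleq-\nabla^\perp\cdot v$ and $W\triangleq-\nabla^\perp\cdot B$, they read
\begin{equation}\label{sqg}
d\theta+[u_\theta\cdot\nabla\theta+\Lambda^\gamma\theta]dt=dW,\qquad u_\theta\triangleq\nabla^\perp\Lambda^{-1}\theta .
\end{equation}
The map $v\mapsto\theta$ is an isometry from the divergence-free fields in $\dot H^{\sigma+1}$ onto $\dot H^\sigma$. The two formulations are thus equivalent, and we use \eqref{sqg}.

Without noise, global weak solutions are due to Resnick \cite{R} for data in $L^2$ and to Marchand \cite{M} for data in $\dot H^{-\frac12}$. For $\gamma<2$ the equation is locally well-posed in $H^{2-\gamma}$ \cite{Mi}. For $\gamma=1$, Leray solutions with $L^2$ data are smooth at positive times \cite{CV}, and they are unique for a residual set of data \cite{Yu}. With noise, martingale solutions exist, and they are path-wise unique if $\gamma>1$ and the data lie in $L^p$ with $p>\frac{2}{\gamma-1}$ \cite{RZZ}.

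Non-uniqueness of weak solutions was first proved by convex integration in \cite{BSV}; see \cite{DGR,IL,BJN} for later progress in the inviscid case. Yamazaki \cite[Theorem 2.2]{Y} proved non-uniqueness in law for \eqref{mom} when
\begin{equation}\label{old}
\gamma\in(0,\tfrac32)\quad\text{and}\quad\Tr((-\Delta)^{4-\frac\gamma2+2\sigma}GG^*)<\infty\text{ for some }\sigma>0 .
\end{equation}
Rougher noises are treated in \cite{HZZ,HLZZ,BLW,WY}. These stochastic results all require $\gamma<\frac32$, and none of them concerns Leray--Hopf solutions.

A second route to non-uniqueness, proposed by Jia and \v{S}ver\'ak \cite{JS}, is the instability of a self-similar solution. With a singular deterministic force it was carried out in \cite{V,ABC}, and with such a force together with noise in \cite{BJLZ,HZZb}. The closest result to ours is due to Mengual and Solera \cite{MS}. For the deterministic QG equations on $\R^2$ with a suitably chosen force, they proved non-uniqueness in Marchand's class if $\gamma<\frac52$ and in Resnick's class if $\gamma<2$. For the unforced 3-d NS equations, non-unique Leray--Hopf solutions were obtained with computer assistance in \cite{HWY} and by a nonlinear cascade through nested swirls in \cite{HQSZ}. Related multiscale data appear for the 2-d Euler equations in \cite{Ch,Co,HQSZb}. To our knowledge, non-uniqueness of Leray--Hopf solutions to \eqref{sqg} was not known for any $\gamma>0$, with or without noise.

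\section{Statement of main results and new ideas to overcome difficulty}

\subsection{Statement of main results}
We write $\|\cdot\|_\sigma$ and $\langle\cdot,\cdot\rangle_\sigma$ for the norm and inner product of $\dot H^\sigma$. The \emph{energy inequality in $\dot H^\sigma$} is the statement that, almost surely (a.s.), for $r=0$ and almost every $r>0$, and for all $t\ge r$,
\begin{equation}\label{energy}
\|\theta(t)\|_\sigma^2+2\int_r^t\|\theta\|_{\sigma+\frac\gamma2}^2dt'\le\|\theta(r)\|_\sigma^2+2\int_r^t\langle\theta,dW\rangle_\sigma+(t-r)\,\mathbb{E}\|W(1)\|_\sigma^2<\infty .
\end{equation}
Leray--Hopf solutions (Definition \ref{def}) satisfy it with $\sigma=-\frac12$. This corresponds to the energy $\|v\|_{\dot H^{1/2}}^2$ used in \cite{Y}.

\begin{theorem}\label{main}
For every $\gamma\in(0,\frac52)$ there exist $A,\omega>0$ with the following property. Suppose that
\begin{equation}\label{noise}
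\Tr((-\Delta)^{3-\gamma}GG^*)<\infty,
\end{equation}
where $G=0$ is allowed, and that $\tin$ is real and mean-zero with
\begin{equation}\label{data}
\widehat{\tin}(k)=A|k|^{\gamma-3}\cos(\omega\log|k|)\quad\text{for all but finitely many }k\in\Z^2 .
\end{equation}
Then \eqref{sqg} has Leray--Hopf solutions $\theta^\alpha$, $\alpha\in[0,1]$, on $[0,\infty)$ starting from $\tin$, whose laws on $[0,T]$ are mutually singular for every $T>0$. Moreover:
\begin{enumerate}
\item each $\theta^\alpha$ is a limit in law of Galerkin approximations whose deterministic initial data converge to $\tin$ in $\dot H^\sigma$ for all $\sigma<2-\gamma$;
\item a.s.\ there is $\mathfrak t>0$ such that $\theta^\alpha\in L^\infty(0,\mathfrak t;B^{2-\gamma}_{2,\infty})$;
\item if $\gamma<2$, then each $\theta^\alpha$ also satisfies the energy inequality in $L^2$.
\end{enumerate}
\end{theorem}

Both ranges of $\gamma$ are optimal, by the following consequence of the classical energy method.

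\begin{theorem}\label{sharp}
Path-wise uniqueness and uniqueness in law hold among Leray--Hopf solutions if $\gamma\ge\frac52$. They hold among those that also satisfy the energy inequality in $L^2$ if $\gamma\ge2$.
\end{theorem}

\begin{remark}\rm
Compared with \eqref{old}, Theorem \ref{main} has a larger range of $\gamma$, a weaker hypothesis on the noise, and a smaller class of solutions. The data \eqref{data} are dense in $\dot H^\sigma$ for every $\sigma<2-\gamma$. Near the origin they equal $c|x|^{1-\gamma}\cos(\omega\log|x|+c')$ up to a smooth function, and they are smooth elsewhere. They are therefore bounded if $\gamma=1$ and H\"older continuous if $\gamma<1$. Taking $G=0$ gives a continuum of solutions to the unforced deterministic equation, in Marchand's class for $\gamma<\frac52$ and in Resnick's class for $\gamma<2$.

We do not prove that the solutions are adapted to the filtration of the noise. We also do not treat noises rougher than \eqref{noise}, which convex integration can handle outside the Leray--Hopf class.
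\end{remark}

\subsection{Difficulties and new ideas to overcome them}
In \cite{Y} two laws are distinguished because one of them violates the energy inequality. Here this is excluded, and we follow the strategy of \cite{JS} instead.
\begin{enumerate}[(A)]
\item We need an unstable scale-invariant solution without a force. Every radial solution of $\partial_t\Theta+\Lambda^\gamma\Theta=0$ solves the QG equations, but the homogeneous radial datum is monotone in $|x|$. We ask only for \emph{discrete} scale invariance and take $|x|^{1-\gamma}\cos(\omega\log|x|)$. For large $\omega$ this is locally a Kolmogorov flow, whose instability is classical \cite{MeS,FS}.
\item Local instability is not enough. The annulus in which the vortex is active moves outward, and it may leave a growing perturbation behind. This is the distinction between convective and absolute instability (e.g., \cite{SS}). We do not construct an eigenfunction directly. We show that a regularized trace of the monodromy operator is exponentially large in the amplitude, whereas it would be at most quadratic if there were no large multiplier.
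\item The noise excites the unstable modes, and solving for them backward in time would destroy adaptedness. We therefore tune $A$ so that the fastest perturbation grows only like $t^{\frac1{20}}$. The noise, of size $t^{\frac12}$, is then negligible as $t\to0$. Weak instability is also used in \cite{JS}, there to localize the data.
\item For $\gamma\le1$ the dissipation does not control the transport term, and low frequencies can sweep the vortex away. We work in a frame that moves with the vortex, and we replace the usual fixed point argument by energy estimates and compactness. The same argument transfers the instability from $\R^2$ to $\T^2$.
\end{enumerate}
Section \ref{sec3} collects the tools, Section \ref{sec4} proves the theorems, and the Appendix contains the proofs of the more routine estimates.

\section{Preliminaries}\label{sec3}

\subsection{Notations and assumptions}
Except in Definition \ref{def} and the proof of Theorem \ref{sharp}, we assume $\gamma\in(0,\frac52)$ and set
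\[
s\triangleq2-\gamma\in(-\tfrac12,2).
\]
Then \eqref{noise} says that $\mathbb E\|W(1)\|_s^2<\infty$. We write $\langle\xi\rangle\triangleq(1+|\xi|^2)^{\frac12}$, and $\|\cdot\|_{HS}$ denotes the Hilbert--Schmidt norm. We fix a smooth radial $\varphi$ with values in $[0,1]$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. For $M\ge2$ we put $\chi_M(\xi)\triangleq\varphi(\xi/M)(1-\varphi(M\xi))$. We let $\mathcal D\triangleq\{\phi:\hat\phi\in C_c^\infty(\R^2\setminus\{0\})\}$.

We treat the tori $\epsilon^{-1}\T^2$, $\epsilon\in(0,1]$, together with the plane, $\epsilon=0$. Let $\nu_\epsilon\triangleq\epsilon^2\sum_{k\in\Z^2\setminus\{0\}}\delta_{\epsilon k}$, let $\nu_0$ be the Lebesgue measure, and write
\[
g(x)=\int\hat g(\xi)e^{i\xi\cdot x}d\nu_\epsilon,\qquad\|g\|_\sigma^2=\int|\xi|^{2\sigma}|\hat g|^2d\nu_\epsilon .
\]
We identify a function on the lattice with the step function that is constant on each square $\epsilon(k+[-\frac12,\frac12)^2)$ and zero on the central one. This embeds $L^2(\nu_\epsilon)$ isometrically in $L^2(\nu_0)$, and all comparisons between different $\epsilon$ refer to this embedding. Conversely, a function whose Fourier transform is continuous off the origin is regarded as periodic by restricting that transform to the lattice.

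For $t>0$ we define
\begin{equation}\label{Q}
\cU_tg\triangleq(\varphi(t^{\frac1\gamma}D)u_g)(0),\qquad Q(g_1,g_2)\triangleq(u_{g_1}-\cU_tg_1)\cdot\nabla g_2 .
\end{equation}
On the plane, $u_g-\cU_tg$ stands for $\int i\xi^\perp|\xi|^{-1}\hat g(\xi)(e^{i\xi\cdot x}-\varphi(t^{1/\gamma}\xi))d\xi$. This integral converges at $\xi=0$ if $\|g\|_s<\infty$ or $|\hat g|\lesssim|\xi|^{\gamma-3}$. The rescaling
\begin{equation}\label{scale}
g\mapsto\epsilon^{\gamma-1}g(\epsilon^\gamma t,\epsilon x)
\end{equation}
takes $\T^2$ to $\epsilon^{-1}\T^2$. It preserves both $\|\cdot\|_s$ and the equation $\partial_tg+Q(g,g)+\Lambda^\gamma g=0$.

\subsection{Estimates at the critical regularity}
Here $t\in[1,\kappa]$ for a fixed $\kappa>1$. Implicit constants may depend on $\kappa$ but not on $\epsilon$. Throughout the paper, the \emph{exponents} $\delta>0$ and $C$ may change from line to line but never depend on $\kappa$. We set
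\[
[H]_N\triangleq\sup_{\xi\ne0}|\xi|^{3-\gamma}\langle\xi\rangle^N\big(|\hat H(\xi)|+|\xi||\nabla\hat H(\xi)|\big).
\]
Let $\cK_H$ act on Fourier transforms through the following kernel, in which $\zeta\triangleq\xi-\eta$:
\begin{equation}\label{kernel}
\cK_H(\xi,\eta)\triangleq\xi^\perp\cdot\eta\left\{\Big(1-\frac{|\xi|^s}{|\eta|^s}\Big)\frac{\hat H(\zeta)}{|\zeta|}+\frac{|\xi|^s}{|\eta|^{s+1}}\Big(\hat H(\zeta)-\varphi(t^{\frac1\gamma}\eta)\hat H(\xi)\Big)\right\}.
\end{equation}
The kernel is set to zero on the diagonal. Taking Fourier transforms shows that
\begin{equation}\label{comm}
\Lambda^s[Q(H,g)+Q(g,H)]=Q(H,\Lambda^sg)+\cK_H\Lambda^sg
\end{equation}
for trigonometric polynomials $g$ and for $g\in\mathcal D$. By density, \eqref{comm} holds against test functions in $\mathcal D$ whenever $\Lambda^sg\in H^3$. For real $H$, the operator $Q(H,\cdot)$ is skew-symmetric. The next two lemmas are proved in the Appendix.

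\begin{lemma}\label{linear}
\begin{enumerate}
\item $\|\cK_H\|_{H^j\to H^j}\lesssim[H]_{4+j}$ for $j=0,1,\dots$.
\end{enumerate}
Suppose next that $[H_\epsilon(t)]_4\lesssim1$ and that $\hat H_\epsilon(t)=\hat H_0(t)$ for $|\xi|\ge C_1\epsilon$, with $C_1$ fixed. Let the operators involving $H_\epsilon$ be computed with $\nu_\epsilon$.
\begin{enumerate}[resume]
\item If $\hat\phi$ is supported in $\{M^{-1}\le|\xi|\le2M\}$, then
\[
\|Q(H_\epsilon,\phi)-Q(H_0,\phi)\|_0+\|\cK_{H_\epsilon}\phi-\cK_{H_0}\phi\|_0\lesssim\epsilon^\delta M^C\|\hat\phi\|_{C^1}.
\]
\item Let $\epsilon_n\to0$, where $\epsilon_n=0$ is allowed. If $w_n$ is bounded in $L^\infty_tL^2\cap L^2_t\dot H^{\frac\gamma2}$ and $w_n(t)\rightharpoonup w(t)$ in $L^2$ for every $t$, then $\cK_{H_{\epsilon_n}}w_n\to\cK_{H_0}w$ strongly in $L^2_tL^2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{nonlinear}
For real trigonometric polynomials $g,g_1,g_2$ and for $\phi\in\mathcal D$,
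\begin{align}
|\langle Q(g,g),g\rangle_s|&\lesssim\|g\|_s\|g\|^2_{s+\frac\gamma2},\label{tri}\\
|\langle\Lambda^sQ(g_1,g_2),\phi\rangle_0|&\lesssim_\phi\big(\|g_1\|_s+\|g_1\|_{s+\frac\gamma2}\big)\big(\|g_2\|_s+\|g_2\|_{s+\frac\gamma2}\big).\label{bi}
\end{align}
\end{lemma}

\subsection{A trace formula and the Kolmogorov flow}
Let $U_0(\tau,\sigma)$, $0\le\sigma\le\tau\le1$, be a strongly continuous evolution family of contractions on a separable Hilbert space $\mathcal H$, and let $S$ be unitary. Let $V(\tau)$ be continuous with $\|V(\tau)\|_{HS}\le\rho$. Let $U$ be the perturbed family, so that $U(\tau,\sigma)=U_0(\tau,\sigma)+\int_\sigma^\tau U_0(\tau,r)V(r)U(r,\sigma)dr$. We define
\begin{equation}\label{I}
\mathcal I\triangleq\iint_{0<\sigma<\tau<1}\Tr\big[V(\tau)U(\tau,\sigma)V(\sigma)U_0(\sigma,0)SU_0(1,\tau)\big]d\sigma d\tau .
\end{equation}

\begin{lemma}\label{trace}
The operator $SU(1,0)$ has finitely many eigenvalues $\mu$ with $|\mu|>4$. There are integers $n_\mu\ge1$ and an absolute constant $C$ such that
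\[
\Big|\mathcal I-\sum_{|\mu|>4}n_\mu\mu\Big|\le C\rho^2 .
\]
\end{lemma}

\begin{proof}
For $|z|<1$ and $\psi\in L^2(0,1;\mathcal H)$, the problem
\[
Y(\tau)=U_0(\tau,0)Y(0)+\int_0^\tau U_0(\tau,\sigma)\psi(\sigma)d\sigma,\qquad Y(0)=zSY(1),
\]
has the unique solution $Y=\mathcal G_z\psi$, with kernel
\[
\mathcal G_z(\tau,\sigma)=1_{\sigma<\tau}U_0(\tau,\sigma)+zU_0(\tau,0)(\Id-zSU_0(1,0))^{-1}SU_0(1,\sigma).
\]
Thus $\mathcal A_z\triangleq V\mathcal G_z$ satisfies $\|\mathcal A_z\|_{HS}\le2\rho$ for $|z|\le\frac12$. We use the regularized determinant $\mathfrak d(z)\triangleq\det_2(\Id-\mathcal A_z)$; see \cite[Chapter 9]{S}. It is holomorphic, it is bounded by $\exp(\frac12\|\mathcal A_z\|_{HS}^2)$, and it vanishes exactly when $\psi=\mathcal A_z\psi$ has a non-zero solution. Through $\psi=VY$, this happens exactly when $1/z$ is an eigenvalue of $SU(1,0)$.

As $\mathcal A_0$ is a Volterra operator, $\mathfrak d(0)=1$, and $(\Id-\mathcal A_0)^{-1}-\Id$ has the kernel $1_{\sigma<\tau}V(\tau)U(\tau,\sigma)$. Hence
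\[
\mathfrak d'(0)=-\Tr\big[((\Id-\mathcal A_0)^{-1}-\Id)\,\partial_z\mathcal A_z|_{z=0}\big]=-\mathcal I .
\]
Let $z_j$ be the zeros of $\mathfrak d$ in $|z|<\frac12$, with multiplicity. Jensen's formula gives $\sum_j\log\frac1{2|z_j|}\le2\rho^2$, and it bounds the mean of $|\log|\mathfrak d||$ over $|z|=\frac12$ by $4\rho^2$. Differentiating the Poisson--Jensen formula at $z=0$ therefore yields
\[
\mathcal I=\sum_j\big(z_j^{-1}-4\bar z_j\big)+O(\rho^2).
\]
Finally, $|z_j^{-1}-4\bar z_j|\lesssim\log\frac1{2|z_j|}$ if $|z_j|\ge\frac14$, and $|4\bar z_j|\lesssim\log\frac1{2|z_j|}$ if $|z_j|<\frac14$.
\end{proof}

We fix $p\triangleq\sqrt{35}/6$ and $\mathcal P(\xi)\triangleq(p^2+\xi^2)^{-\frac12}$ for $\xi\in\R$. The inviscid QG equations, linearized at a Kolmogorov flow with streamwise wave number $p$, are generated by $-i\cos X\,(1-\mathcal P(D_X))$. On Bloch waves $\sum_jc_je^{i(j+\beta)X}$ with $|\beta|\le\frac12$, this operator acts as $\mathsf J\mathsf D_\beta$ on $\ell^2(\Z)$, where
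\[
(\mathsf Jc)_j\triangleq-\tfrac i2(c_{j-1}+c_{j+1}),\qquad(\mathsf D_\beta c)_j\triangleq d_jc_j,\qquad d_j\triangleq1-\mathcal P(j+\beta).
\]
We need the following form of the instability from \cite{MeS,FS}.

\begin{lemma}\label{kolm}
If $|\beta|\ge\frac16$, then $\mathsf J\mathsf D_\beta$ has no eigenvalue with positive real part. If $|\beta|<\frac16$, it has exactly one. This eigenvalue $\lambda(\beta)$ is real and continuous in $\beta$.
\end{lemma}

\begin{proof}
Write $\mathsf D=\mathsf D_\beta$. We have $\inf_{j\ne0}d_j>0$, and $d_0<0$ if and only if $|\beta|<\frac16$. Since $\mathsf J$ is skew-adjoint, eigenvectors $c,c'$ with eigenvalues $\lambda,\lambda'$ satisfy $(\lambda+\bar\lambda')\langle\mathsf Dc,c'\rangle=0$. So the form $\langle\mathsf D\cdot,\cdot\rangle$ vanishes on the span of the eigenvectors with $\re\lambda>0$. If $d_0\ge0$, such an eigenvector would satisfy $\mathsf Dc=0$, which is impossible. If $d_0<0$, the span meets $\{c_0=0\}$ trivially, so its dimension is at most one. The antilinear map $\mathsf C:(c_j)\mapsto((-1)^j\bar c_j)$ commutes with $\mathsf J$ and $\mathsf D$, so the eigenvalue must be real.

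For existence, let $d_0<0$, let $e_0$ be the unit vector at $j=0$, and let $\Pi$ be the orthogonal projection onto $\{c_0=0\}$. For $\lambda>0$ the Lax--Milgram theorem gives a unique $w=w_\lambda$ in the range of $\Pi$ with
\[
\lambda\mathsf D^{-1}w-\Pi\mathsf Jw=\mathsf Je_0 .
\]
By uniqueness $\mathsf Cw=w$. Hence $(\mathsf Jw)_0$ is real and equals $-\re\langle w,\mathsf Je_0\rangle=-\lambda\langle\mathsf D^{-1}w,w\rangle$. It follows that $\mathsf D^{-1}(e_0+w)$ is an eigenvector for $\lambda$ as soon as $\langle\mathsf D^{-1}w,w\rangle=1/|d_0|$.

The left side is continuous in $\lambda$ and tends to $0$ as $\lambda\to\infty$. It tends to infinity as $\lambda\to0$. Otherwise a weak limit $c\in\ell^2$ of $e_0+w_\lambda$ would satisfy $c_0=1$ and $c_{j+1}=-c_{j-1}$ for $j\ne0$, which is impossible. So the eigenvalue exists. Since $\mathsf J\mathsf D-\mathsf J$ is compact, it is isolated and of finite multiplicity, hence continuous in $\beta$.
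\end{proof}

\section{Proofs of Theorems \ref{main}--\ref{sharp}}\label{sec4}

After symmetrization, the symbol of $u_\theta\cdot\nabla\theta$ is $\frac12\xi^\perp\cdot\eta(|\eta|^{-1}-|\zeta|^{-1})$, which is at most $|\xi|^2|\eta|^{-\frac12}|\zeta|^{-\frac12}$ in modulus. The nonlinearity thus extends to a continuous quadratic map from $\dot H^{-\frac12}(\T^2)$ to $\dot H^{-4}(\T^2)$.

\begin{define}\label{def}\rm
Let $\gamma>0$, $\tin\in\dot H^{-\frac12}$, and $\mathbb E\|W(1)\|^2_{-1/2}<\infty$. A \emph{Leray--Hopf solution} of \eqref{sqg} consists of a filtered probability space, a Wiener process $W$ with the given covariance relative to the filtration, and an adapted process $\theta$ with $\theta(0)=\tin$. We require that $\theta$ has weakly continuous paths in $\dot H^{-\frac12}$, solves \eqref{sqg} in distributions, and satisfies \eqref{energy} with $\sigma=-\frac12$.
\end{define}

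By the Burkholder--Davis--Gundy inequality, the law of the corresponding $v$ is a martingale solution in the sense of \cite[Definition 4.1]{Y}, for any $\iota\le\frac\gamma2$ there. Let $P_n$ be the projection onto frequencies $|k|\le n$. The Galerkin system is
\begin{equation}\label{gal}
d\theta+[P_n(u_\theta\cdot\nabla\theta)+\Lambda^\gamma\theta]dt=P_ndW,\qquad\theta=P_n\theta .
\end{equation}
We recall the proof of the next standard fact in the Appendix.

\begin{proposition}\label{compact}
Assume \eqref{noise}. Let $\theta_j$ solve \eqref{gal} with $n=n_j\to\infty$ and with deterministic data converging to $\tin$ in $\dot H^{-\frac12}$. Then a subsequence converges in law in $C_{\rm loc}([0,\infty);\dot H^{-5})$ to a Leray--Hopf solution. If $\gamma<2$ and the data converge in $L^2$, the limit also satisfies the energy inequality in $L^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{sharp}]
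The difference $g=\theta_1-\theta_2$ of two solutions with the same noise and datum solves
\[
\partial_tg+\Lambda^\gamma g+u_g\cdot\nabla\theta_1+u_{\theta_2}\cdot\nabla g=0 .
\]
Let $\gamma\ge\frac52$, so that $\theta_1,\theta_2\in L^\infty_t\dot H^{-\frac12}\cap L^2_t\dot H^{\frac34}$. Multiplication maps $H^{\frac34}\times H^{-\frac12}$ to $H^{-\frac34}$. The last two terms therefore lie in $L^2_t\dot H^{-\frac74}$, and we may test with $\Lambda^{-1}g$. As $u_g\cdot\nabla\Lambda^{-1}g=0$, we get
\[
\tfrac12\tfrac d{dt}\|g\|_{-\frac12}^2+\|g\|_{\frac34}^2\le C\|\theta_2\|_{\frac34}\|g\|_{-\frac12}\|g\|_{\frac34}.
\]
In the second case we test with $g$, and Ladyzhenskaya's inequality gives
\[
\tfrac12\tfrac d{dt}\|g\|_0^2+\|g\|_1^2\le C\|\theta_1\|_1\|g\|_0\|g\|_1 .
\]
In both cases Gronwall's inequality shows that $g=0$. Uniqueness in law follows from the Yamada--Watanabe theorem.
\end{proof}

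We turn to Theorem \ref{main}. For $A\ge0$ and $\omega>0$, we define on $\R^2$
\[
\hat\Theta(t,\xi)\triangleq A|\xi|^{\gamma-3}\cos(\omega\log|\xi|)e^{-t|\xi|^\gamma},\qquad K\triangleq e^{2\pi/\omega},\qquad(Sf)(x)\triangleq Kf(Kx).
\]
The vortex $\Theta$ is invariant under \eqref{scale} with $\epsilon=K^{-1}$, and $[\Theta]_N\lesssim_N1$ on $[1,\kappa]$ for every $N$. As $\Theta$ is radial,
\[
u_\Theta-\cU_t\Theta=\Omega\,x^\perp,\qquad\nabla\Theta=\Upsilon x
\]
with radial functions $\Omega$ and $\Upsilon$; in particular $Q(\Theta,\Theta)=0$. For $t>0$, both $\nabla\Theta$ and $\Omega(x)=-\int_0^1r\Lambda\Theta(rx)dr$ are bounded with all their derivatives. By \eqref{comm}, the linearization at $\Theta$, written for $f=\Lambda^sg$, is
\begin{equation}\label{L}
\partial_tf+\Lambda^\gamma f+Q(\Theta,f)+\cK_\Theta f=0 .
\end{equation}

This equation commutes with rotations. On the angular mode $L^2_m\triangleq\{f(|x|)e^{im\arg x}\}\cap L^2$ we have $Q(\Theta,\cdot)=im\Omega$, so \eqref{L} is a bounded perturbation of the fractional heat equation there. Summing over $m$ and using Lemma \ref{linear}(1), we obtain a propagator $\mathbf U(t,t')$ on $L^2(\R^2)$ with the energy identity
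\begin{equation}\label{Lenergy}
\|f(t)\|_0^2+2\int_{t'}^t\|f\|_{\frac\gamma2}^2dr=\|f(t')\|_0^2-2\re\int_{t'}^t\langle\cK_\Theta f,f\rangle_0dr .
\end{equation}
Projecting onto each $L^2_m$ shows that $\mathbf U$ gives every weakly continuous $L^2$-valued solution of \eqref{L} tested against $\mathcal D$. The monodromy operator is $\cT\triangleq S\mathbf U(K^\gamma,1)$. Scale invariance gives $\|\mathbf U(K^{\gamma\ell},1)\|=\|\cT^\ell\|$.

\begin{proposition}\label{floquet}
Let $a\triangleq\frac1{20}$. There exist $A,\omega>0$ such that $\cT$ has spectral radius $K^{\gamma a}$. For these there exist $m\ne0$, $\mu\in\mathbb C$ with $|\mu|=K^{\gamma a}$, and a non-zero solution $f:(0,\infty)\to L^2_m$ of \eqref{L} such that
\begin{equation}\label{dss}
Sf(K^\gamma t)=\mu f(t).
\end{equation}
Moreover, on every interval $[1,\kappa]$, the functions $f_M\triangleq\chi_M(D)(\varphi(\cdot/M)f)\in L^2_m$ satisfy
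\begin{equation}\label{fM}
\|f-f_M\|_{C^1_tH^3}\lesssim M^{-\delta},\qquad\|\hat f_M\|_{C^1_tC^1_\xi}\lesssim M^C .
\end{equation}
\end{proposition}

We fix these $A,\omega,f$ and return to $\T^2$. Let $\bar\theta(t)\triangleq e^{-t\Lambda^\gamma}\tin$. We define a real mean-zero function $h(t)$ by
\[
\widehat{\Lambda^sh}(t,k)\triangleq\int_{k+[-\frac12,\frac12)^2}\widehat{\re f}(t,\xi)d\xi,\qquad k\ne0 .
\]
By \eqref{dss}, $\|h(t)\|_s\lesssim t^a$. Given a solution $\theta$ of \eqref{gal} that starts at a positive time, let $Z$ be the adapted $C^1$ process that starts at $0$ and solves $\dot Z=\cU_t(\theta(t,\cdot+Z))$. Then $\vartheta(t)\triangleq\theta(t,\cdot+Z(t))$ solves
\begin{equation}\label{frame}
d\vartheta+[P_nQ(\vartheta,\vartheta)+\Lambda^\gamma\vartheta]dt=d\tilde W,\qquad d\tilde W\triangleq(P_ndW)(\cdot+Z).
\end{equation}
We measure the error by $E(t)\triangleq\|\vartheta(t)-\bar\theta(t)-\alpha h(t)\|_s$.

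\begin{proposition}\label{step}
There exist $b\in(a,2a)$, $\ell\in\mathbb N$, $q_0\in\mathbb N$, and $C_0\ge1$ such that the following holds with $\kappa\triangleq K^{\gamma\ell}$ and $t_q\triangleq\kappa^{-q}$. Let $q\ge q_0$, $\alpha\in[0,1]$, and $n\ge t_q^{-2/\gamma}$, and let $\vartheta$ solve \eqref{frame} on $[t_q,t_{q-1}]$. Outside an event of probability at most $C_0t_q^{1/3}$, the bound $E(t_q)\le t_q^b$ implies
\[
E(t_{q-1})\le t_{q-1}^b\qquad\text{and}\qquad E(t)\le C_0t^b\quad\forall\,t\in[t_q,t_{q-1}].
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Propositions \ref{floquet}--\ref{step}]
The sets
\[
\mathcal C_\alpha(t)\triangleq\Big\{g:\inf_{Y\in\T^2}\|g(\cdot+Y)-\bar\theta(t)-\alpha h(t)\|_s\le C_0t^b\Big\}
\]
are closed in $\dot H^{-5}$. Let $\theta_j$ solve \eqref{gal} on $[t_j,\infty)$ with $n=\lceil t_j^{-2/\gamma}\rceil$ and $\theta_j(t_j)=P_n(\bar\theta+\alpha h)(t_j)$. These data converge to $\tin$ in $\dot H^\sigma$ for all $\sigma<s$. By \eqref{dss} and $f(1)\in H^3$, we have $E(t_j)\lesssim t_j^{a+3/\gamma}$, so $E(t_j)\le t_j^b$ for large $j$. Iterating Proposition \ref{step} gives, for $q_0\le q<j$,
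\[
\mathbf P\big(\theta_j(t)\in\mathcal C_\alpha(t)\ \ \forall\,t\in[t_j,t_q]\big)\ge1-Ct_q^{1/3}.
\]
We apply Proposition \ref{compact} to $\theta_j(t_j+\cdot)$ and call the limit $\theta^\alpha$. In a Skorokhod representation, the event above occurs for infinitely many $j$ with probability at least $1-Ct_q^{1/3}$. Letting $q\to\infty$, we conclude that a.s.
\begin{equation}\label{germ}
\theta^\alpha(t)\in\mathcal C_\alpha(t)\quad\text{for all sufficiently small }t>0 .
\end{equation}
Since $\bar\theta$ is bounded in $B^s_{2,\infty}$, assertions (1)--(3) follow.

The mutual singularity follows from \eqref{germ} once we show that, for $\alpha\ne\alpha'$, the sets $\mathcal C_\alpha(t_q)$ and $\mathcal C_{\alpha'}(t_q)$ are disjoint for all large $q$. Suppose that they meet for infinitely many $q$, and apply \eqref{scale} with $\epsilon=t_q^{1/\gamma}=K^{-\ell q}$. By \eqref{data} and \eqref{dss}, the rescaled functions satisfy
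\begin{equation}\label{rescaled}
\hat{\bar\theta}=\hat\Theta\ \text{ for }|\xi|\ge C_1\epsilon,\qquad\Lambda^sh=t_q^a\,\Pi_\epsilon\re(e^{i\varsigma_q}f).
\end{equation}
Here $\varsigma_q\in[0,2\pi]$, and $\Pi_\epsilon$ is the orthogonal projection of $L^2(\nu_0)$ onto $L^2(\nu_\epsilon)$. There are $Y_q\in[-\frac\pi\epsilon,\frac\pi\epsilon]^2$ with
\begin{equation}\label{close}
\|(\bar\theta+\alpha h)(1,\cdot+Y_q)-(\bar\theta+\alpha'h)(1)\|_s\le2C_0t_q^b .
\end{equation}
Let $\mathcal S$ be a fixed closed square away from the origin on which $\hat\Theta(1)\ne0$. Then
\[
\min\{1,|Y_q|^2\}\lesssim\int_{\mathcal S}|e^{iY_q\cdot\xi}-1|^2d\nu_\epsilon\lesssim t_q^{2a}.
\]
Along a subsequence, $t_q^{-a}Y_q\to c\in\R^2$ and $\varsigma_q\to\varsigma$. Dividing \eqref{close} by $t_q^a$ and passing to the limit, we find
\[
\Lambda^s(c\cdot\nabla\Theta(1))=(\alpha'-\alpha)\re(e^{i\varsigma}f(1)).
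\]
We now evolve both sides by \eqref{L}. As $m\ne0$, the functions $f$ and $\bar f$ are orthogonal, so the norm of the right side grows like $t^a$. On the other hand, differentiating $Q(\Theta,\Theta)=0$ in $x$ shows that $\Lambda^s(c(t)\cdot\nabla\Theta(t))$ solves \eqref{L} whenever $\dot c=\cU_t(c\cdot\nabla\Theta)$. By radial symmetry this vector is parallel to $c^\perp$, so $|c(t)|$ is constant. The norm of the left side is therefore $O(t^{-1/\gamma})$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{floquet}}
We first find an unstable multiplier in $L^2_m$ for the equation of $g$ itself,
\begin{equation}\label{g}
\partial_tg+\Lambda^\gamma g+im\Omega g=im\Upsilon\Lambda^{-1}g .
\end{equation}
We take $m\to\infty$ with $\omega\triangleq m/p$.

\subsubsection{Logarithmic coordinates}
Let $r=|x|$ and $z_0\triangleq\gamma-1+i\omega$. In terms of the Bessel function $J_1$,
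\[
\Omega=-\frac{2\pi A}r\re I_0,\qquad\Upsilon=-\frac{2\pi A}r\re I_1,\qquad I_l\triangleq\int_0^\infty k^{z_0+l-1}e^{-tk^\gamma}J_1(kr)dk .
\]
We use Weber's integral \cite[(10.22.43)]{DLMF},
\begin{equation}\label{weber}
\int_0^\infty k^{z-1}J_n(k)dk=2^{z-1}\frac{\Gamma(\frac{n+z}2)}{\Gamma(\frac{n+2-z}2)},\qquad-n<\re z<\tfrac32 .
\end{equation}
Let $\mathcal J(z)$ denote the right side for $n=1$; it is holomorphic for $\re z>-1$. We insert $e^{-y}=\frac1{2\pi i}\int_{\re w=c}\Gamma(w)y^{-w}dw$ into $I_l$, first with $c$ slightly below $1+\frac l\gamma$, and then shift the contour. With $y\triangleq t(\omega/r)^\gamma$, this gives
\[
I_l=\mathcal J(z_0)\,\omega^lr^{-z_0-l}F_l(y),\qquad F_l(y)\triangleq\frac1{2\pi i}\int_{\re w=c}\Gamma(w)y^{-w}\frac{\mathcal J(z_0+l-\gamma w)}{\mathcal J(z_0)\,\omega^{l-\gamma w}}dw,
\]
for every $0<c<1+\frac l\gamma$. By Stirling's formula, the last fraction tends to $1$ as $\omega\to\infty$, and it is $O(\langle w\rangle^C)$ on the contour uniformly in large $\omega$. Since $\Gamma(w)$ decays exponentially there,
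\begin{equation}\label{F}
F_l(y)\to e^{-y}\ \text{ locally uniformly on }(0,\infty),\qquad|yF_1(y)|\lesssim\min\{y,y^{-1}\}^{\frac13}.
\end{equation}
The second bound comes from the choices $c=\frac23$ and $c=\frac43$.

We now set $t=K^{\gamma\tau}$ for $\tau\in[0,1]$, $X\triangleq\omega\log r-\arg(-\mathcal J(z_0))$, and $g=r^{-1}Y(X)e^{im\arg x}$. Up to a constant factor this identifies $L^2_m$ unitarily with $L^2(\R)$, and $S$ becomes the shift $Y\mapsto Y(\cdot+2\pi)$. Two applications of \eqref{weber} with $n=m$ show that $\omega r^{-1}\Lambda^{-1}$ becomes the Fourier multiplier
\[
\mathcal P_m(\xi)=\frac\omega2\,\frac{\Gamma(\bar z)\,\Gamma(z+\frac12)}{\Gamma(\bar z+\frac12)\,\Gamma(z+1)},\qquad z=\frac{m+i\omega\xi}2 .
\]
We have $|\mathcal P_m|=\mathcal P$, and $\mathcal P_m\to\mathcal P$ pointwise.

Given $R>0$, we choose $A$ so that $4\pi^2\gamma pA|\mathcal J(z_0)|\omega^{-\gamma}=R$. Then \eqref{g} becomes
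\begin{equation}\label{Y}
\partial_\tau Y+\frac{2\pi\gamma t}\omega\Lambda^\gamma Y+iRy\re[e^{-iX}F_0(y)]Y=VY,\qquad V\triangleq iRy\re[e^{-iX}F_1(y)]\,\mathcal P_m(D_X),
\end{equation}
where $\Lambda^\gamma$ acts through the identification. The left side generates a family of contractions $U_0$. Since $|dy|/y=\gamma\,dX/\omega$, \eqref{F} gives
\begin{equation}\label{V}
\|V\|\lesssim R,\qquad\|V\|_{HS}^2\lesssim R^2\omega,
\end{equation}
with constants that depend only on $\gamma$. Let $\mathcal I^{(m)}$ be the quantity \eqref{I} for \eqref{Y}.

\subsubsection{The limit of the trace}
For $c\ge0$, let $\mathcal I_\beta(c)$ be the quantity \eqref{I} on $\ell^2(\Z)$ with $U_0=e^{(\tau-\sigma)c\mathsf J}$, $V=c\mathsf J(\mathsf D_\beta-\Id)$, and $S=\Id$. We claim that for fixed $R$,
\begin{equation}\label{limit}
\lim_{m\to\infty}\frac{2\pi\gamma}\omega\mathcal I^{(m)}=\int_0^\infty\int_{-\frac12}^{\frac12}e^{2\pi i\beta}\,\mathcal I_\beta(Ry_0e^{-y_0})\,d\beta\,\frac{dy_0}{y_0}.
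\end{equation}
By \eqref{V} and dominated convergence, we may fix $\sigma<\tau$ in \eqref{I}. Put
\[
\mathcal Z\triangleq U(\tau,\sigma)V(\sigma)U_0(\sigma,0)SU_0(1,\tau),
\]
and let $\mathbf 1$ be the indicator of $[0,2\pi)$. For $y_0>0$, consider the cell $[2\pi n,2\pi n+2\pi)$ that contains the point where $(\omega/r)^\gamma=y_0$. A superscript $y_0$ will denote conjugation by the translation that takes this cell to $[0,2\pi)$. Each cell corresponds to a set of $y_0$ of measure $2\pi\gamma/\omega$ for $dy_0/y_0$. Summing over the cells, we obtain
\begin{equation}\label{cells}
\frac{2\pi\gamma}\omega\Tr[V(\tau)\mathcal Z]=\int_0^\infty\Tr\big[(\mathbf 1V^{y_0}(\tau))(\mathcal Z^{y_0}\mathbf 1)\big]\frac{dy_0}{y_0}.
\end{equation}

Let $c\triangleq Ry_0e^{-y_0}$. The Hilbert--Schmidt norm of a product $v(X)\mathcal P(D_X)$ is $(2\pi)^{-\frac12}\|v\|_{L^2}\|\mathcal P\|_{L^2}$. Hence \eqref{F} and dominated convergence show that
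\[
\mathbf 1V^{y_0}\to\mathbf 1\,ic\cos X\,\mathcal P(D_X)\quad\text{strongly in }L^2(dy_0/y_0;HS).
\]
By \eqref{V}, the second factor $\mathcal Z^{y_0}\mathbf 1$ is bounded in the same space. To identify its weak limit, we fix $y_0$.

The operators $V^{y_0}$ converge strongly to $ic\cos X\,\mathcal P(D_X)$. A fixed $Y\in C_c^\infty(\R)$ corresponds to a function $g$ supported where $r\approx\omega y_0^{-1/\gamma}$, and so $\|\Lambda^\gamma g\|_0\lesssim\|g\|_{H^3}\lesssim\|g\|_0$ uniformly in $m$. Thus the dissipative term of \eqref{Y} tends to zero on $Y$. Multiplication by $e^{-ic\tau\cos X}$ preserves $C_c^\infty$, so Duhamel's formula shows that $U_0^{y_0}(\tau,\sigma)\to e^{-ic(\tau-\sigma)\cos X}$ strongly. By the Dyson series, $U^{y_0}$ and $\mathcal Z^{y_0}$ also converge strongly to their analogues for the $2\pi$-periodic generator $-ic\cos X\,(1-\mathcal P(D_X))$.

We may therefore pass to the limit in \eqref{cells}. The trace per cell of a periodic operator is the integral over $\beta$ of the traces of its Bloch fibers, and $S$ acts on the fiber $\beta$ as $e^{2\pi i\beta}$. This proves \eqref{limit}.

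\subsubsection{An unstable multiplier}
The eigenvalues of $e^{c\mathsf J\mathsf D_\beta}$ are the exponentials of those of $c\mathsf J\mathsf D_\beta$. By Lemmas \ref{trace} and \ref{kolm}, uniformly in $\beta$,
\[
\mathcal I_\beta(c)=\begin{cases}n\,e^{c\lambda(\beta)}+O(c^2)\ \text{ for some }n\ge1&\text{if }|\beta|<\frac16\text{ and }e^{c\lambda(\beta)}>4,\\ O(c^2)&\text{otherwise.}\end{cases}
\]
Our choice of $p$ ensures that $\cos(2\pi\beta)\ge\frac12$ in the first case, so the large terms cannot cancel. Keeping only those with $y_0\in[1,2]$ and $\beta$ near $0$, we see that the real part of \eqref{limit} is at least $c_1e^{c_1R}-CR^2$ for large $R$, with $c_1>0$.

Suppose that for infinitely many $m$ the monodromy operator of \eqref{g} had no eigenvalue of modulus greater than $4$. Lemma \ref{trace} and \eqref{V} would then bound \eqref{limit} by $CR^2$, which is false for large $R$. We fix such an $R$ and then take $m\ge2$ so large that also $4K^{-s}>K^{\gamma a}$. We obtain a non-zero solution $g$ of \eqref{g} on $(0,\infty)$ with $Sg(K^\gamma t)=\mu_0g(t)$ and $|\mu_0|>4$.

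The operator $g\mapsto im\Omega g+u_g\cdot\nabla\Theta$ is bounded on $H^j\cap L^2_m$ for every $j\ge0$. Parabolic smoothing thus gives $g(t)\in H^j$ for all $j$. In particular $g(t)\in\dot H^s$ if $s\ge0$. If $s<0$, then $\Theta$ and $u_\Theta$ are bounded, so this operator, which equals $\nabla\cdot(u_\Theta g+\Theta u_g)$, takes values in $\dot H^{-1}\cap L^2\subset\dot H^s$. Duhamel's formula then reads
\begin{equation}\label{neumann}
\big(\mu_0-Se^{-(K^\gamma-1)\Lambda^\gamma}\big)g(1)\in L^2\cap\dot H^s .
\end{equation}
The operator $Se^{-(K^\gamma-1)\Lambda^\gamma}$ is a contraction on both spaces, so a Neumann series again gives $g(t)\in\dot H^s$.

Because $m\ge2$, we have $\cU_tg=0$. By \eqref{comm}, $\Lambda^sg$ solves \eqref{L}. Hence $\cT$ has the eigenvalue $K^{-s}\mu_0$, whose modulus exceeds $K^{\gamma a}$.

\subsubsection{Tuning the amplitude}
We keep $\omega$ fixed, vary $A$, and write $\cT_A$. On each $L^2_m$ the propagator is norm-continuous in $A$. Suppose that $A_n\to A$, $f_n\rightharpoonup0$, and $\|f_n\|_0\le1$. The corresponding solutions of \eqref{L} then tend weakly to zero at each time. By \eqref{Lenergy} and Lemma \ref{linear}(3),
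\[
\limsup_{n\to\infty}\|\cT_{A_n}f_n\|_0\le1 .
\]
This has two consequences. First, the essential norm of $\cT_A$ is at most one, so its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. Second, $\limsup_{|m|\to\infty}\|\cT_A|_{L^2_m}\|\le1$, locally uniformly in $A$.

Let $\varrho_m(A)$ be the maximum of $1$ and the spectral radius of $\cT_A|_{L^2_m}$. It is continuous in $A$, because the spectrum is upper semicontinuous and isolated eigenvalues persist. By the second consequence, $\varrho\triangleq\sup_m\varrho_m$ is continuous, and it is the maximum of $1$ and the spectral radius of $\cT_A$. Since $\varrho(0)=1$ and $\varrho$ exceeds $K^{\gamma a}$ somewhere, there is $A>0$ with $\varrho(A)=K^{\gamma a}$. An eigenvalue $\mu$ of this modulus occurs in some $L^2_m$, and it yields $f$ as in \eqref{dss}. On $L^2_0$, equation \eqref{L} is the fractional heat equation, so $m\ne0$.

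\subsubsection{Concluding the proof of Proposition \ref{floquet}}
By Lemma \ref{linear}(1) and \eqref{kernel}, the operator $\mathcal L(t)\triangleq im\Omega+\cK_\Theta$ is bounded on every $H^j\cap L^2_m$ and smooth in $t$. Hence $f\in C^\infty((0,\infty);H^j)$ for all $j$.

Next we show that $f$ decays in space. For $\delta<\min\{\gamma,1\}$,
\[
|x||\Omega(x)|\le\int|\hat\Theta|\min\{2,|\xi||x|\}d\xi\lesssim|x|^{1-\delta}.
\]
By \eqref{cut} in the Appendix, $\|1_{|x|>\rho}\cK_\Theta f\|_0\lesssim M^{-\delta}+\rho^{-1}M^C$ for every $M\ge2$. Thus $\mathcal Lf$ is bounded in $L^2(\langle x\rangle^{2\delta}dx)$, locally in time, for small $\delta$.

Since $e^{-t|\xi|^\gamma}$ is H\"older continuous, $e^{-t\Lambda^\gamma}$ is bounded on this weighted space for small $\delta$. By interpolation with $\delta=0$, the norm of $Se^{-(K^\gamma-1)\Lambda^\gamma}$ on it is less than $|\mu|$ once $\delta$ is small enough. The argument used for \eqref{neumann} now shows that $f$ is bounded in $L^2(\langle x\rangle^{2\delta}dx)$, locally in time. In particular $\hat f\in H^\delta\subset L^{2+\delta}$.

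The errors from the spatial, low-frequency and high-frequency cut-offs are therefore all polynomially small, that is, $\|f-f_M\|_{C_tL^2}\lesssim M^{-\delta}$. Interpolation with the uniform bounds in $C^2_tH^j$ gives the first estimate in \eqref{fM}. The second follows from the compact support of $\varphi(\cdot/M)f$. \qed

\subsection{Proof of Proposition \ref{step}}

\subsubsection{Bounds on the residual}
We first show that on $\T^2$, for small $t$,
\begin{equation}\label{base}
\|Q(\bar\theta,\bar\theta)(t)\|_s\lesssim|\log t|^{\frac12}.
\end{equation}
Let $\Theta^\sharp\triangleq(1-\varphi(2D))\Theta$ and $u^\sharp\triangleq u_{\Theta^\sharp}$. Their Fourier transforms are symbols of order $\gamma-3$, uniformly in $t\le1$. Hence both are smooth off the origin and decay rapidly, uniformly in $t$. Poisson summation gives, on $\{|x|<5\}$,
\[
\bar\theta=\Theta^\sharp+\psi,\qquad u_{\bar\theta}-\cU_t\bar\theta=u^\sharp+w,
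\]
with $\psi$ and $w$ bounded in every $C^j$. Moreover, $w(0)=0$ for small $t$. Indeed, the periodization of $\Theta^\sharp$ is even, and $\cU_tg=u_g(0)$ for a trigonometric polynomial $g$ of fixed degree once $t$ is small. So $w=x_1w_1+x_2w_2$ with smooth $w_1,w_2$. As $u^\sharp\cdot\nabla\Theta^\sharp=0$,
\[
Q(\bar\theta,\bar\theta)=u^\sharp\cdot\nabla\psi+\sum_{j=1}^2w_j\cdot x_j\nabla\Theta^\sharp+w\cdot\nabla\psi .
\]
The Fourier transforms of $u^\sharp$ and $x_j\nabla\Theta^\sharp$ are $O(\langle\xi\rangle^{\gamma-3}e^{-t|\xi|^\gamma/2})$. This proves \eqref{base}.

From now on we apply \eqref{scale} with $\epsilon=t_q^{1/\gamma}$ and keep the same letters. Time ranges over $[1,\kappa]$, and \eqref{rescaled} holds. By placing smooth bumps at the exceptional frequencies in \eqref{data}, we may regard $\bar\theta$ as the function $H_\epsilon$ of Lemma \ref{linear}, with $H_0=\Theta$. The projection $P_n$ becomes the projection $P$ onto $|\xi|\le n\epsilon$, where $n\epsilon\ge\epsilon^{-1}$.

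Let $M\triangleq\epsilon^{-c_0}$ with a small $c_0>0$. We define $\tilde h$ by restricting the Fourier transform of $t_q^a\Lambda^{-s}\re(e^{i\varsigma_q}f_M)$ to the lattice, and we set
\[
\Xi\triangleq\bar\theta+\alpha\tilde h,\qquad g\triangleq\vartheta-P\Xi .
\]
By \eqref{frame},
\begin{equation}\label{err}
dg+\big[\Lambda^\gamma g+P\big(Q(\Xi,g)+Q(g,\Xi)+Q(g,g)+F\big)\big]dt=d\tilde W,
\end{equation}
where
\begin{align*}
F\triangleq{}&Q(\bar\theta,\bar\theta)+\alpha\big[\partial_t\tilde h+\Lambda^\gamma\tilde h+Q(\bar\theta,\tilde h)+Q(\tilde h,\bar\theta)\big]\\
&+\alpha^2Q(\tilde h,\tilde h)+\big[Q(\vartheta,\vartheta)-Q(\Xi+g,\Xi+g)\big].
\end{align*}
We bound the four terms in $\dot H^s$.
\begin{itemize}
\item The first is $O(t_q|\log t_q|^{\frac12})$ by \eqref{base} and the rescaling.
\item By \eqref{fM}, $f_M$ solves \eqref{L} up to an error $O(M^{-\delta})$ in $L^2$. By \eqref{comm} and Lemma \ref{linear}(2), the second term is thus $O(t_q^a(M^{-\delta}+\epsilon^\delta M^C))$.
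\item The third is $O(t_q^{2a}M^C)$ by \eqref{fM}.
\item Every part of the fourth contains the factor $(\Id-P)\bar\theta$, which is $O(e^{-(n\epsilon)^\gamma/2})$ in every Sobolev norm. While $\|g\|_s\le1$, the other factors are bounded by powers of $n\epsilon$. So this term is $O(t_q)$.
\end{itemize}
Likewise, $\|h-\tilde h\|_s\lesssim t_q^a(M^{-\delta}+\epsilon M^C)$. Taking $c_0$ small, we find $b'\in(a,2a)$, independent of $\kappa$, such that while $\|g\|_s\le1$,
\begin{equation}\label{res}
\|F\|_s+\|\Xi-P\Xi\|_s+\|h-\tilde h\|_s\lesssim t_q^{b'},\qquad[\tilde h]_4+\|\tilde h\|_s+\|\tilde h\|_{s+\frac\gamma2}\lesssim t_q^{a/2}.
\end{equation}
In particular $E=\|g\|_s+O(t_q^{b'})$. We fix $b\in(a,b')$. Since $\cT$ has spectral radius $K^{\gamma a}$, we can then fix $\ell$ so that
\begin{equation}\label{ell}
1+\|\cT^\ell\|^2<\kappa^{2b}.
\end{equation}

\subsubsection{Bounds on the noise and the energy estimate}
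The martingale $\tilde W$ has quadratic variation at most $Ct_q\,dt$ in $\dot H^s$, by \eqref{noise} and because translations are isometries. By Doob's inequality, outside an event of probability $O(t_q^{1/3})$,
\begin{equation}\label{good}
\sup_{t\in[1,\kappa]}\Big(\|\tilde W(t)-\tilde W(1)\|_s+\Big|\int_1^t1_{\{\|g\|_s\le1\}}\langle g,d\tilde W\rangle_s\Big|\Big)\le t_q^{1/3}.
\end{equation}
Note that $t_q^{1/3}=o(t_q^{2b})$, since $b<\frac1{10}$. The rest of the argument is deterministic.

Consider a path that satisfies \eqref{good} and the hypothesis on $E$, so that $\|g(1)\|_s\le(1+o(1))t_q^b$. While $\|g\|_s\le1$, It\^o's formula and \eqref{comm} give
\begin{multline}\label{ito}
\|g(t)\|_s^2+2\int_1^t\|g\|_{s+\frac\gamma2}^2dr=\|g(1)\|_s^2+O(t_q^{1/3})\\
-2\int_1^t\Big[\langle\cK_\Xi\Lambda^sg,\Lambda^sg\rangle_0+\langle Q(g,g)+F,g\rangle_s\Big]dr .
\end{multline}
By \eqref{tri}, the dissipation absorbs the cubic term while $\|g\|_s$ is below a small constant. Lemma \ref{linear}(1), \eqref{res}, Gronwall's inequality and a continuity argument then give, for large $q$,
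\begin{equation}\label{apriori}
\sup_{[1,\kappa]}\|g\|_s^2+\int_1^\kappa\|g\|_{s+\frac\gamma2}^2dr\lesssim t_q^{2b}.
\end{equation}
This proves the bound $E(t)\le C_0t^b$.

\subsubsection{Concluding the proof of Proposition \ref{step}}
Suppose that $E(t_{q-1})\le t_{q-1}^b$ fails along a sequence of such paths with $q\to\infty$, where $n$ and $\alpha$ may vary. By \eqref{apriori}, $w_q\triangleq t_q^{-b}\Lambda^sg$ is bounded in $L^\infty_tL^2\cap L^2_t\dot H^{\frac\gamma2}$. We test \eqref{err} with $\Lambda^s\phi$ for $\phi\in\mathcal D$. By \eqref{bi}, \eqref{res}, \eqref{good} and \eqref{apriori}, uniformly in $t$,
\[
\langle w_q(t)-w_q(1),\phi\rangle_0=-\int_1^t\Big[\langle w_q,\Lambda^\gamma\phi-Q(\bar\theta,\phi)\rangle_0+\langle\cK_{\bar\theta}w_q,\phi\rangle_0\Big]dr+o(1).
\]
The integrand is bounded. Hence, along a subsequence, $w_q(t)\rightharpoonup w(t)$ for every $t\in[1,\kappa]$, and $\|w(1)\|_0\le1$. By Lemma \ref{linear}(2)--(3), $w$ solves \eqref{L}, so that $w(\kappa)=\mathbf U(\kappa,1)w(1)$.

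We now divide \eqref{ito} by $t_q^{2b}$. The terms with $\cK_{\tilde h}$, $Q(g,g)$ and $F$ tend to zero by \eqref{tri}, \eqref{res} and \eqref{apriori}. The term with $\cK_{\bar\theta}$ converges by Lemma \ref{linear}(3), and the dissipation is weakly lower semicontinuous. Together with \eqref{Lenergy}, this gives
\begin{align*}
\limsup_{q\to\infty}\|w_q(\kappa)\|_0^2&\le1-2\int_1^\kappa\Big[\|w\|_{\frac\gamma2}^2+\re\langle\cK_\Theta w,w\rangle_0\Big]dr\\
&=1+\|w(\kappa)\|_0^2-\|w(1)\|_0^2\le1+\|\cT^\ell\|^2 .
\end{align*}
By \eqref{ell}, $E(t_{q-1})<\kappa^bt_q^b=t_{q-1}^b$ for large $q$ in the subsequence. This is a contradiction. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{compact}}
We follow \cite{FG}. The nonlinearity is orthogonal to $\Lambda^{-1}\theta$. So the $\theta_j$ satisfy \eqref{energy} with $\sigma=-\frac12$ as an equality, with $P_nW$ in place of $W$. The Burkholder--Davis--Gundy inequality bounds their moments in $L^\infty_t\dot H^{-\frac12}\cap L^2_t\dot H^{\frac{\gamma-1}2}$, locally in time. The equation then bounds them in $C^{\frac14}_t\dot H^{-4}$. Their laws are thus tight in $C_{\rm loc}\dot H^{-5}\cap L^2_{\rm loc}\dot H^{-\frac12}$.

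In a Skorokhod representation, a subsequence of the pairs of solution and noise converges a.s.\ to a pair $(\theta,W)$. The process $W$ is a Wiener process for the filtration that this pair generates. The convergence in $L^2_t\dot H^{-\frac12}$ allows us to pass to the limit in the nonlinearity and, by \cite[Lemma 2.1]{DGT}, in the stochastic integral. Along a further subsequence, the norms $\|\theta_j(r)\|_{-1/2}$ and the stochastic integrals converge for almost every time. Lower semicontinuity gives \eqref{energy} for almost every $t$, and weak continuity extends it to all $t\ge r$. The nonlinearity is also orthogonal to $\theta$, so the same argument applies with $\sigma=0$ when $\gamma<2$. \qed

\subsection{Proof of Lemma \ref{linear}}
We claim that for $N\ge4$,
\begin{equation}\label{major}
|\cK_H(\xi,\eta)|\lesssim[H]_N\Big(|\zeta|^{\gamma-2}\langle\zeta\rangle^{1-N}+\frac{|\eta|^{\gamma-1}}{|\xi|+|\eta|}\langle|\xi|+|\eta|\rangle^{1-N}\Big).
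\end{equation}
If $|\eta|\le\frac12|\xi|$, then $|\zeta|\approx|\xi|$ and
\[
|\hat H(\zeta)-\varphi(t^{1/\gamma}\eta)\hat H(\xi)|\lesssim[H]_N|\eta||\xi|^{\gamma-4}\langle\xi\rangle^{1-N}.
\]
Inserting this in \eqref{kernel} gives \eqref{major}. Now let $|\eta|>\frac12|\xi|$. The terms containing $\hat H(\zeta)$ are $O(|\zeta||\hat H(\zeta)|)$. For $|\eta|\le2|\xi|$ this follows from $|\xi^\perp\cdot\eta|\le|\zeta||\eta|$ and the mean value theorem. For $|\eta|>2|\xi|$ it follows from $|\zeta|\approx|\eta|$ and $s>-1$. The term containing $\hat H(\xi)$ is $O([H]_N|\eta|^{\gamma-2})$ and is supported in $|\xi|\le2|\eta|\le4$. This proves \eqref{major}.

The first majorant is an integrable convolution kernel, and the second is square-integrable on $\R^4$. This remains true for $\nu_\epsilon$, uniformly in $\epsilon$, because the singular lattice points are omitted. Together with $\langle\xi\rangle\lesssim\langle\zeta\rangle\langle\eta\rangle$, this proves (1).

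Let $\cK_H^M$ have the kernel $\cK_H(\xi,\eta)\chi_M(\xi)\chi_M(\eta)\chi_M(\zeta)$. Then
\begin{equation}\label{cut}
\|(\cK_H-\cK_H^M)f\|_0\lesssim M^{-\delta}[H]_4\big(\|f\|_0+\|f\|_{\frac\gamma2}\big),\qquad\|\cK_H^M(\cdot,\cdot)\|_{C^1(\R^4)}\lesssim M^C[H]_4 .
\end{equation}
The second bound is clear from \eqref{kernel}. For the first, the square-integrable majorant has $L^2$ norm $O(M^{-\delta})$ on the removed set. For the convolution majorant, we split the removed set into three parts.
\begin{itemize}
\item On $|\zeta|\notin[\frac2M,\frac M2]$, its $L^1$ norm is $O(M^{-\delta})$.
\item On $|\eta|\ge\frac M2$, we use $\|1_{|\eta|\ge M/2}\hat f\|_{L^2}\lesssim M^{-\gamma/2}\|f\|_{\gamma/2}$.
\item On $|\xi|\le\frac2M$ or $|\eta|\le\frac2M$, we use that the majorant lies in $L^r$ for some $r>1$, together with the inequalities of Young and H\"older.
\end{itemize}

For fixed $M$, the operator $\cK_{H_0}^M$ is compact. If $C_1\epsilon<M^{-1}$, then \eqref{cut} also gives
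\[
\|\cK^M_{H_\epsilon}-\cK^M_{H_0}\|_{HS}\lesssim\epsilon M^C .
\]
Assertion (3) follows by dominated convergence in time and then letting $M\to\infty$. The bound on $\cK$ in (2) follows by using these two estimates with the cut-off parameter $M'=\epsilon^{-c}$ for a small $c>0$.

For the transport term, let $\Phi(\xi)\triangleq\xi\hat\phi(\xi)$. Then
\[
\widehat{Q(H,\phi)}(\xi)=-\int\hat H(\zeta)\frac{\zeta^\perp}{|\zeta|}\cdot\big[\Phi(\xi-\zeta)-\varphi(t^{\frac1\gamma}\zeta)\Phi(\xi)\big]d\nu_\epsilon(\zeta).
\]
The bracket has $L^2_\xi$ norm $O(M^C\|\hat\phi\|_{C^1}\min\{1,|\zeta|\})$. Inserting $\chi_{M'}(\zeta)$ therefore costs $O(M'^{-\delta}M^C\|\hat\phi\|_{C^1})$. The remaining integrand is Lipschitz and compactly supported, so its discretization costs $O(\epsilon(MM')^C\|\hat\phi\|_{C^1})$. The same choice of $M'$ completes the proof. \qed

\subsection{Proof of Lemma \ref{nonlinear}}
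The constant drift $\cU_tg$ does not contribute to \eqref{tri}. After symmetrization in $\eta\leftrightarrow-\xi$, the trilinear form has the symbol
\[
\frac{\xi^\perp\cdot\eta}{2|\zeta|}\big(|\eta|^{2s}-|\xi|^{2s}\big).
\]
Let $l$ and $L$ be the smallest and the largest of $|\xi|,|\eta|,|\zeta|$. Since $|\xi^\perp\cdot\eta|\le lL$, the symbol is $O(l(L^{2s}+l^{2s}))$. We decompose dyadically and bound the $L^1$ norm of the lowest block of $\hat g$ by $l^{1-s}\|g\|_s$. The form is then at most
\[
C\|g\|_s\sum_{l\le L}\big[(l/L)^\gamma+(l/L)^{2+s}\big]c_L^2,\qquad\text{where }\sum_Lc_L^2\lesssim\|g\|^2_{s+\frac\gamma2}.
\]
This proves \eqref{tri}.

For \eqref{bi}, let $g^{\rm lo}\triangleq\varphi(t^{1/\gamma}D)g$. Because $s<2$ and $s+\frac\gamma2>0$,
\[
\|\nabla g^{\rm lo}\|_{L^\infty}+\|\nabla u_{g^{\rm lo}}\|_{L^\infty}\lesssim\|g\|_s,\qquad\|g-g^{\rm lo}\|_0\lesssim\|g\|_{s+\frac\gamma2}.
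\]
So each of $u_g-\cU_tg$ and $g-g^{\rm lo}(0)$ is the sum of a function bounded by $C|x|\|g\|_s$ and a function of $L^2$ norm at most $C\|g\|_{s+\gamma/2}$. After an integration by parts, the left side of \eqref{bi} is a constant multiple of
\[
\Big|\int(g_2-g_2^{\rm lo}(0))\,(u_{g_1}-\cU_tg_1)\cdot\nabla\Lambda^s\bar\phi\,dx\Big| .
\]
The periodization of $\nabla\Lambda^s\phi$, multiplied by $\langle x\rangle^2$, is bounded in $L^1\cap L^\infty$ of $[-\frac\pi\epsilon,\frac\pi\epsilon]^2$, uniformly in $\epsilon$. This proves \eqref{bi}. \qed

\end{document}
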